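\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\T}{\mathbb T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fj}{\mathfrak j}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\tr}{tr}
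\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title[Modularity of Shafarevich--Tate classes]{Congruences of newforms and modularity of Shafarevich--Tate classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $A$ be an abelian variety over $\Q$ which is a quotient of $J_0(N)$. We show that every element of its Shafarevich--Tate group becomes trivial under an embedding of $A$ into a quotient of some $J_0(M)$. This proves a conjecture of Jetchev and Stein. We make no assumption on the rank, on the order of the class, or on the residual Galois representations.

The proof rests on congruences, modulo arbitrary powers of a prime, between a given newform and families of newforms of analytic rank one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

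\section*{Introduction}

Let $A\subset C$ be abelian varieties over $\Q$. Following Mazur, a class in $H^1(\Q,A)$ is \emph{visible in $C$} if it dies in $H^1(\Q,C)$. The corresponding torsor is then the fiber of $C\to C/A$ above a rational point. Every class is visible in a suitable Weil restriction. Cremona--Mazur \cite{CM} and Agashe--Stein \cite{AS} found many elements of Shafarevich--Tate groups that are visible for a more arithmetic reason, namely a congruence with a newform of positive rank. In this paper we show that such congruences account for the whole Shafarevich--Tate group.

\medskip\noindent\textbf{The main result}

Call an abelian variety over $\Q$ \emph{modular} if it is a quotient, not necessarily optimal, of some $J_0(N)$. The following was conjectured by Jetchev and Stein \cite[Conj.~7.1.1]{JS}.

\begin{thmx}[Corollary \ref{cor:main}]\label{thm:A}
Let $A$ be a modular abelian variety over $\Q$ and let $n\ge1$. There is an embedding of $A$ into a modular abelian variety $C$ such that every element of $\Sha(A/\Q)[n]$ is visible in $C$.
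\end{thmx}

In particular, every curve of genus one over $\Q$ with points everywhere locally is a coset of an elliptic curve in a quotient of some $J_0(M)$. We do not assume that $\Sha(A/\Q)$ is finite.

For elliptic curves, classes of order $2$ or $3$ were treated in \cite[Prop.~7.2.1]{JS}, using their visibility in abelian surfaces. The strongest earlier result known to us is due to Tamiozzo \cite{Ta}. It covers $\Sha(E/\Q)[p]$ for a semistable elliptic curve $E$ and a good prime $p>3$, when the representation on $E[p]$ is surjective and satisfies ramification hypotheses. He uses the level raising construction of Bertolini--Darmon \cite{BD}, and its nontriviality comes from the Iwasawa main conjecture. We also raise the level, but use no main conjecture. A preprint version of \cite{JS} proposes variants for $J_1(N)$, and with $J_0(M)$ itself as the target. We do not address these.

\medskip\noindent\textbf{Congruences with forms of rank one}

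Our rational points come from the next statement. Here $p$ is any prime and $N$ is prime to $p$.

\begin{thmx}[Theorem \ref{thm:density}]\label{thm:B}
In the $p$-adic Hecke algebra of weight two cusp forms of level $\Gamma_0(Np^\infty)$, the newforms of analytic rank one without complex multiplication are Zariski dense.
\end{thmx}

The density of forms with prescribed ramified types at $p$ is studied in \cite{EP,FS}. We use such types to prescribe the root number. To control the analytic rank we assemble the $p$-adic logarithms of Heegner points, which occur in the formula of \cite{BDP}, into elements of the Hecke algebra. We prove an identity between these elements and central $L$-values in all weights. Since the vanishing of a central value does not refer to $p$, we can then change the prime and argue by induction on the level, as in the ``killing ramification'' of \cite{KW}. Forms are counted through ranks over an Iwasawa algebra, a method of \cite{CE,Ma}. In level one, the nonvanishing of almost all central values that this induction uses is also proved in \cite{Xu}.

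\medskip\noindent\textbf{From congruences to visibility}

Theorem \ref{thm:B} lets us move a Selmer class to a product of newforms of analytic rank one. Raising the level at one Kolyvagin prime at a time gives many ramified visible classes. By duality, these generate all Selmer classes up to an obstruction. The obstruction can be nonzero: a visible class becomes divisible, while elements of $\Sha(A/\Q)$ need not be divisible in $H^1(\Q,A)$, see \cite{Cr}. We bound it uniformly in the auxiliary primes, and then divide the given class by a large power of $p$ in a first-order deformation made from Taylor--Wiles primes \cite{TW}. As in \cite{FKP}, we work modulo a large power of $p$ and allow errors of bounded exponent.

\section*{Guide for the reader}

Section \ref{sec:prelim} collects general lemmas. Section \ref{sec:density} proves Theorem \ref{thm:B}, and is used afterwards only through Corollary \ref{cor:approx}. Section \ref{sec:construction} constructs visible classes and isolates the obstruction, which is removed in Section \ref{sec:obstruction}.

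\section*{Notation and Conventions}

Fix a prime $p$ and an isomorphism $\overline\Q_p\simeq\mathbb C$. Let $G$ be the absolute Galois group of $\Q$, let $\tau\in G$ be a complex conjugation, and let $\varepsilon$ be the $p$-adic cyclotomic character. For a finite set of places $S\ni p,\infty$, let $G_S$ be the largest quotient of $G$ unramified outside $S$. For $\ell\ne p$ we write $\varphi_\ell$ for a lift of the arithmetic Frobenius, and $\iota_\ell$ for an element of inertia generating its maximal pro-$p$ quotient. Cartier duals are denoted by $M^*$.

Newforms are cuspidal with trivial character. Outside \S\ref{sec:density} they have weight two. The \emph{tame level} is the prime-to-$p$ part of the level. Galois representations of newforms are twisted so as to have determinant $\varepsilon$. In weight two, $A_f$ is the abelian variety of $f$, and $V_f\subset V_pA_f$ is the summand attached to $f$. It has dimension two over the completed Hecke field $E_f$. An abelian variety is modular if and only if it is isogenous to a product of $A_f$'s.

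Let $\cW$ be the category of $G$-modules $W=V/T$, where $V$ is a finite direct sum of $V_f$'s and $T$ is a stable lattice. These $f$ are the \emph{factors} of $W$. We identify $W[p^n]$ with $T/p^n$ and put $W^*=\Hom(T,\mu_{p^\infty})$, which has the same factors. The \emph{Kummer classes} in $H^1(\Q,V)$ are the sums of classes coming from the spaces $A_f(\Q)\otimes\Q_p$.

Let $a\mapsto a^*$ be the anti-involution of $\Z_p[[G]]$ with $g^*=\varepsilon(g)g^{-1}$, and put $\tr(a)=a+a^*$. These elements generate a closed subring $\T$, whose elements we call \emph{Hecke operators}. Each $t\in\T$ acts on the representation of $f$ by a scalar $t(f)$. Hecke operators commute with all $G$-maps and are self-adjoint for Cartier duality. Their maximal ideals decompose each $W$ functorially into \emph{blocks}, according to the semisimple residual representation. Let $\fe\subset\T$ be the ideal generated by $\tr(g)-2$ for $g\in[G,G]$. It kills every module on which $G$ acts through an abelian quotient, and it vanishes at no newform.

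We use the following facts freely.
\begin{enumerate}
\item[(F1)] The $V_f$ are absolutely irreducible \cite{R1}. Hence $\Z_p[[G]][1/p]$ acts on $V$ through $\prod\End_{E_f}(V_f)$, and an ideal of $\T$ vanishing at no factor contains an element acting on $V$ as a power of $p$. A left ideal of $\Z_p[[G]]$ that kills no nonzero vector of $V$ also contains such a Hecke operator, because $\tr(a^*a)=2a^*a$.
\item[(F2)] The image of $G$ in $\mathrm{GL}(V)$ contains an open subgroup of $\Z_p^\times$, see \cite{Bo}. If $z$ is central in a group, then $z-1$ kills its cohomology (Sah's lemma).
\item[(F3)] For $\ell\ne p$ we have $H^1(\Q_\ell,V)=0$, so $H^1(\Q_\ell,W)$ is finite. If $W$ is unramified at $\ell$, evaluation at $\iota_\ell$ identifies this group with $W^{\varphi_\ell=\ell}$.
\item[(F4)] If $f$ has weight two and analytic rank $r\le1$, then $A_f(\Q)\otimes\Q$ has dimension $r$ over the Hecke field and $\Sha(A_f/\Q)$ is finite \cite{GZ,KL}.
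\item[(F5)] If $P\in A_f(\overline\Q)$ is not torsion, then $\log_{\omega_f}(P)\ne0$, see \cite[Thm.~1.1]{BSW}.
\item[(F6)] Among the quadratic twists of a newform with prescribed components at finitely many places, including $\infty$ and the bad primes, infinitely many have analytic rank $0$ or $1$, as the root number dictates \cite[Thm.~B]{FH}.
\end{enumerate}

\section{Preliminaries on Galois cohomology}\label{sec:prelim}

\subsection{Visible classes}

Every object of $\cW$ is a direct summand of $C[p^\infty]$ for a modular abelian variety $C$.

\begin{definition}
A finite $G$-module $M$ is \textbf{modular} if it embeds in an object of $\cW$. A class $c\in H^1(\Q,M)$ is \textbf{visible} if there is a $G$-embedding of $M$ into a modular abelian variety $C$ such that $c$ dies in $H^1(\Q,C)$. A class in $H^1(\Q,W)$ is visible if it comes from a visible class of some $W[p^n]$.
\end{definition}

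Modular modules are closed under direct sums and subquotients.

\begin{lemma}\label{lem:vis}
\begin{enumerate}
\item Visible classes form subgroups, which are preserved by $G$-maps between modular modules or objects of $\cW$.
\item If such a map is injective, a class with visible image is visible.
\item If $z\in H^1(\Q,T)$ becomes a Kummer class in $H^1(\Q,V)$, then $z$ mod $p^n$ is visible.
\item If $A$ is modular and $c\in H^1(\Q,A[p^n])$ is visible, then the image of $c$ in $H^1(\Q,A)$ is visible in a modular abelian variety.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $M\subset C$ kills $c$, and let $\psi:M\to C'$ be a $G$-map to a modular abelian variety. Then $C'$ embeds in $(C\times C')/\{(x,-\psi x):x\in M\}$, where $\psi(c)$ dies. This gives (4) and the functoriality in (1). The addition map $M\oplus M\to M$ gives the rest of (1), and (2) is clear. For (3), write $T$ as a summand of $T_pC$. The cokernel of $C(\Q)\otimes\Z_p\to H^1(\Q,T_pC)$ is torsion free, so $z$ comes from $C(\Q)\otimes\Z_p$.
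\end{proof}

\subsection{Locally divisible classes}

Call $c\in H^1(\Q,W)$ \textbf{locally divisible} if it is zero at every place $v\ne p$, and comes from $H^1(\Q_p,V)$ at $p$. Classes in the $p^\infty$-Selmer group of a modular abelian variety have this property.

\begin{lemma}\label{lem:locp}
For each $W$ there is an integer $b_W$ with the following property. Let $x\in H^1(\Q_p,W[p^m])$ come from $H^1(\Q_p,T)$, and let $n\ge m+b_W$. Then the image of $x$ under any $G$-map $W[p^n]\to W'=V'/T'$, with $W'\in\cW$, comes from $H^1(\Q_p,V')$.
\end{lemma}

\begin{proof}
Since $H^0(\Q_p,V)=0$, the left ideal generated by the $g-1$, for $g$ in the decomposition group at $p$, contains a Hecke operator $t$ acting on $W$ as a power $p^{b_W}$. This $t$ kills $H^0(\Q_p,W'^*)$, hence its dual $H^2(\Q_p,T')$, hence the cokernel of $H^1(\Q_p,V')\to H^1(\Q_p,W')$. Finally, $x$ is divisible by $t$ in $H^1(\Q_p,W[p^n])$.
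\end{proof}

\begin{remark}\label{rem:move}
Let $c$ be locally divisible and let $W$ be unramified outside $S$. For large $m$, the class $c$ has a \emph{good representative} $c_m\in H^1(G_S,W[p^m])$, meaning one that is zero on $S\setminus\{p\}$ and comes from $H^1(\Q_p,T)$ at $p$. Let $n\ge m+b_W$, and let $W[p^n]\to W'$ be a $G$-map such that $c_m$ is zero at every prime outside $S$ where $W'$ ramifies. By Lemma \ref{lem:locp} and (F3), the image of $c_m$ is again locally divisible.
\end{remark}

\subsection{Degeneracy maps}

For an open subgroup $U\subset\PGL_2(\widehat\Z)$, let $X_U/\Q$ be the complete modular curve, which may be geometrically disconnected. Its Picard variety $J_U$ is modular. Suppose that $U\supset\PGL_2(\Z_\ell)$ with $\ell\ne p$. Let $U'\subset U$ be the subgroup of level $\Gamma_0(\ell)$, with degeneracy maps $\pi_1,\pi_2:X_{U'}\to X_U$, and put
$$u_\ell=2(\pi_1^*-\pi_2^*):J_U[p^\infty]\to J_{U'}[p^\infty].$$

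\begin{lemma}\label{lem:ihara}
The kernel of $u_\ell$ is killed by $2\fe$. The map $u_\ell$ sends $J_U[p^\infty]^{\varphi_\ell=\ell}$ into the $p$-divisible group of the maximal split torus in the reduction of $J_{U'}$ at $\ell$. It induces the zero map on $H^1(\Q_\ell,\cdot)$.
\end{lemma}

\begin{proof}
By Ihara's lemma \cite[\S4]{R2}, the kernel of $\pi_1^*-\pi_2^*$ dies on a principal congruence cover of $X_U$. It therefore consists of characters of deck groups with values in $\mu_{p^\infty}$. Components and deck transformations are defined over a cyclotomic field, so $[G,G]$ acts trivially on it.

Modulo $\ell$, the curve $X_{U'}$ is two copies of $X_U$ glued at the supersingular points \cite{DR}. On these copies $(\pi_1,\pi_2)$ is $(\mathrm{id},\mathrm{Fr})$ and $(\mathrm{Fr},\mathrm{id})$, and $\mathrm{Fr}^*=\ell\varphi_\ell^{-1}$. If $\varphi_\ell x=\ell x$, then $y=(\pi_1^*-\pi_2^*)x$ is trivial on both copies, so it lies in the torus. There $\varphi_\ell=\ell w$ for an involution $w$, and $2y=(1+w)y$ lies in the split part.

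By (F3), every class in $H^1(\Q_\ell,J_U[p^\infty])$ comes from the submodule $J_U[p^\infty]^{\varphi_\ell=\ell}$. Its image thus comes from a divisible group $H^1(\Q_\ell,\mu_{p^\infty}^{\oplus r})$. The target is finite, so the image is zero.
\end{proof}

\subsection{Linear algebra of cocycles}\label{subsec:cocycles}

Fix a block, let $L$ be the field cut out by its residual representation, and let $S$ contain the primes ramified in $L$. Let $\Pi_S$ be the Galois group over $\Q$ of the maximal pro-$p$ extension of $L$ unramified outside $S$. The $G_S$-modules of this block and their cocycles factor through $\Pi_S$.

Fix $g_1=\tau,g_2,\dots,g_d\in G$ which generate $\Pi_S$ and include generators of the subgroup fixing $L$. By the Frattini argument, $\Pi_{S\cup Q}$ is generated by the $g_i$ and the $\iota_q$ for $q\in Q$.

A cocycle $z$ is determined by the column $\vec z$ of its values on generators. Its value on a profinite word $w$ is the product of the row of Fox derivatives of $w$ with $\vec z$. The coboundaries form the image of the column $\partial=(g-1)_g$, where $g$ runs over the generators.

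\begin{lemma}\label{lem:homotopy}
\begin{enumerate}
\item Let a profinite group $\cF$ act on $V$ with the same image as $G$. Let $\partial$ and $\Phi$ be matrices over $\Z_p[[\cF]]$ such that $V\xrightarrow{\partial}V^d\xrightarrow{\Phi}V^{d'}$ is exact. There are matrices $h_0,h_1$ over $\Z_p[[\cF]]$ such that $\partial h_0+h_1\Phi$ acts on $V^d$ as a power of $p$.
\item For $\Psi\in M_d(\Z_p[[G]])$ there are $t_\Psi\in\T$ and $P\in\T[X]$ such that, for every $f$, we have $P(\Psi)\Psi=t_\Psi$ on $V_f^d$ and $t_\Psi(f)=(2d)!\det_{E_f}(\Psi\mid V_f^d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), the sequence stays exact when $V$ is replaced by the semisimple algebra $\prod\End_{E_f}(V_f)$. It then splits as a sequence of right modules, and we clear denominators. For (2), Newton's identities express the characteristic polynomial of $\Psi$, multiplied by $(2d)!$, through the traces of the powers of $\Psi$. These are Hecke operators. Now apply Cayley--Hamilton.
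\end{proof}

\section{Density of newforms of analytic rank one}\label{sec:density}

In this section $N$ is prime to $p$, and newforms may have any even weight $k$.

\subsection{Counting with completed modular symbols}

Let $K=\PGL_2(\Z_p)$, with principal congruence subgroups $K_n$, and put $\Lambda=\Z_p[[K]][1/p]$. For a finitely generated $\Lambda$-module $X$, let $\rk X$ be its rank over the Noetherian domain $\Z_p[[K_2]][1/p]$, divided by $[K:K_2]$. Torsion refers to this domain.

Let $\St$ be the group of divisors of degree zero on $\mathbb P^1(\Q)$. Let $\Gamma_N\subset\PGL_2(\Z)$ consist of the matrices that are upper triangular modulo $N$, and put
$$\cM_N=\Lambda\otimes_{\Z[\Gamma_N]}\St.$$
For a finite dimensional $\overline\Q_p$-representation $\Xi$ of $K$, the space $\Hom_K(\cM_N,\Xi)$ is the space of modular symbols $\Hom_{\Gamma_N}(\St,\Xi)$. Write $\Sym_k=\Sym^{k-2}\otimes\det^{1-k/2}$. If $\Xi$ is the tensor product of $\Sym_k$ and a smooth representation, the Eichler--Shimura isomorphism decomposes this space into Eisenstein eigenspaces and eigenspaces of newforms of weight $k$ and tame level dividing $N$.

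\begin{lemma}\label{lem:M}
The module $\cM_N$ is finitely generated and torsion free. Let $H\subset K$ be a closed subgroup. If $y\in\cM_N$ is killed by all continuous $HK_n$-invariant linear forms for all $n$, then it is killed by all continuous $H$-invariant linear forms.
\end{lemma}

\begin{proof}
Let $\Gamma'=\Gamma_N\cap\Gamma(p^2)$, a free group on generators $\gamma_1,\dots,\gamma_r$. Then $\cM_N$ is a direct summand of $M'[1/p]$, where $M'=\Z_p[[K]]\otimes_{\Z[\Gamma']}\St$. Since $\St$ is the dualizing module of $\Gamma'$, the module $M'$ is the cokernel of $(\gamma_i-1)_i:\Z_p[[K]]\to\Z_p[[K]]^r$. The closure $K'$ of $\Gamma'$ is a Poincar\'e duality group of dimension three, so $H^1(K',\Z_p[[K]])=0$. Hence $M'$ embeds in a free module.

The coinvariants $M'_{HK_n}$ are sums of groups $H_0(\Gamma'',\St\otimes\Z_p)=H^1(\Gamma'',\Z_p)$ with $\Gamma''\subset\Gamma'$ of finite index. They are therefore $\Z_p$-free, and their inverse limit is $M'_H$.
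\end{proof}

The case $H=1$ shows that the closed algebra generated by the $T_\ell$, $\ell\nmid Np$, on $\cM_N$ acts faithfully on symbols of weight two. By Chebotarev's theorem $\T$ acts on $\cM_N$, with $\tr(\varphi_\ell)$ acting as $T_\ell$. On the eigenspace of a newform $f$ of any weight, $t$ then acts by $t(f)$.

A \emph{test sequence} is a sequence of representations $\Xi_n$ of one of two kinds:
$$\Xi_n\subset\overline\Q_p[K/K_n],\quad\dim\Xi_n\gg p^{3n};\qquad\text{or}\qquad
\Xi_n\subset\bigoplus_{k\le n}\Sym_k^{\oplus(k-1)},\quad\dim\Xi_n\gg n^3.$$

\begin{lemma}\label{lem:rank}
For every finitely generated $X$ and every test sequence,
$$\dim\Hom_K(X,\Xi_n)=(\rk X+o(1))\dim\Xi_n.$$
If $\rk X=0$, this also holds with $K$ replaced by any open subgroup.
\end{lemma}

\begin{proof}
Suppose first that $\rk X=0$. It suffices to show that the kernel of a nonzero $a\in\Z_p[[K_i]]$ on $\Xi_n$ has dimension $o(\dim\Xi_n)$, for $i\ge2$. We may assume $p\nmid a$. The kernel of $a$ on $C_j=C(K_i/K_j,\F_p)$ has dimension $\delta_j\dim C_j$ with $\delta_j\to0$, by Harris's theorem (see \cite{BLLS}). This settles the first kind.

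For the second, let $P_n\subset C(K_i,\F_p)$ be the reduction of the lattice of integral functions in the span of the matrix coefficients of the $\Sym_k$, $k\le n$. By the Stone--Weierstrass theorem $C_j\subset P_{n'}$ for some $n'$, so $P_n\subset C_jP_n\subset P_{n+n'}$. The middle space is induced from $K_j$, hence filtered by copies of $C_j$. The kernel of $a$ on $P_n$ thus has dimension at most $\delta_j\dim P_{n+n'}$. As $j$ is arbitrary, this dimension is $o(n^3)$.

In general, $\Lambda$ is prime because $K$ has no nontrivial finite normal subgroup \cite{AB}. Its ring of fractions is therefore simple Artinian. So there are maps in both directions between some $X^a$ and $\Lambda^b$, with $b/a=\rk X$, whose cokernels are torsion. The first case now gives both inequalities.
\end{proof}

Let $Z$ be the set of eigensystems at which an ideal $\mathfrak a\subset\T$ vanishes, or the complement of this set. Apply the lemma to $\cM_N$ and $\cM_N/\mathfrak a\cM_N$. We find that $Z$ contributes $(r_N(Z)+o(1))\dim\Xi_n$ to $\Hom_K(\cM_N,\Xi_n)$, where the \emph{density} $r_N(Z)$ does not depend on the test sequence. Eisenstein eigensystems contribute $o(\dim\Xi_n)$, since boundary symbols come from invariants of finitely many unipotent elements. A set of newforms of bounded level is \emph{negligible} if it has $o(k^2)$ members of weight at most $k$.

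\begin{lemma}\label{lem:signs}
Suppose that $r_N(Z)>0$.
\begin{enumerate}
\item The newforms in $Z$ of level dividing $N$ and root number $+1$ do not form a negligible set.
\item The weight two newforms in $Z$ of root number $-1$ contribute $\gg p^{3n}$ to the space $\Hom_K(\cM_N,\overline\Q_p[K/K_n])$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace $N$ by a minimal divisor for which the density is positive. Forms of smaller tame level then contribute $o(\dim\Xi_n)$. The Fricke involution acts $\Lambda$-linearly on $\cM_N$, and $Z$ has positive density in its $w$-eigenspace for some $w=\pm1$. A newform of level $N$ in this eigenspace has root number $(-1)^{k/2}w$. For (1), use the test sequence made of the weights with $(-1)^{k/2}=w$.

For (2), let $\chi$ be a character of $\Z_p^\times$ of conductor $p^n$, with $n\ge4$, and let $p^c$ be the conductor of $\chi^2$. Induce to $K$ the character $g\mapsto\chi(\det g/g_{22}^2)$ of the matrices that are upper triangular modulo $p^c$. The result is an irreducible representation of $K/K_n$ of dimension $\gg p^n$, which determines $\chi^{\pm1}$. A representation of $\PGL_2(\Q_p)$ containing it is a principal series of inertial type $\chi^{\pm1}$, with local root number $\chi(-1)$. The isotypic components with $\chi(-1)=w$ form the required test sequence.
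\end{proof}

\subsection{Heegner points and central values}

Call a fundamental discriminant $D$, possibly $D=1$, \emph{admissible} if its character $\chi_D$ equals $1$ at every prime dividing $6Np$. Let $D>0>D'$ be admissible and coprime, and let $\chi$ be the associated genus character of $\Q(\sqrt{DD'})$. Choose a prime of this field above each $\ell\mid Np$, taking at $p$ the one given by our embedding. This gives compatible Heegner points $x_{\mathfrak b}$, indexed by ideal classes, on all $X_0(M)$ with $M\mid(Np)^\infty$. For $f$ of weight two and tame level dividing $N$, let $P_{D,D'}(f)$ be the image of $\sum\chi(\mathfrak b)(x_{\mathfrak b}-\infty)$ in $A_f(\Q(\sqrt D,\sqrt{D'}))$.

\begin{lemma}\label{lem:L}
There is $\cL_{D,D'}\in\T$ such that, for all these $f$,
$$\cL_{D,D'}(f)=\prod_{\ell\mid Np}L_\ell(f,1)^{-1}\cdot\log_{\omega_f}P_{D,D'}(f).$$
\end{lemma}

\begin{proof}
Let $F_f$ be the abelian integral from $\infty$ of $\sum_{(n,Np)=1}a_n(f)q^n\,dq/q$, on $X_0(N^3p^m)$ for large $m$. Since $\chi$ is trivial on the primes above $Np$, the right side equals $\sum\chi(\mathfrak b)F_f(x_{\mathfrak b})$. The $x_{\mathfrak b}$ lie in the component $\mathcal U$ of the ordinary locus through $\infty$. This is a smooth affine formal scheme with irreducible special fiber, independent of $m$, and it carries the Frobenius lift $\phi:q\mapsto q^p$.

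We claim that $F_f$ is rigid analytic on $\mathcal U$. The modular parametrization $\psi$ maps $\mathcal U$ to the identity component of the N\'eron model of $A_f$. Put $\psi'=p\psi-a_p\psi\phi+\psi\phi^2$, omitting the last term if $p$ divides the level of $f$. If $A_f$ has good or toric reduction, then $\psi'$ is zero on the special fiber. Otherwise the reduction is unipotent, hence killed by a power of $p$. In all cases a multiple of $\psi'$ lands in the formal group, so $\log_{\omega_f}\circ\psi'$ is rigid analytic. The function $F_f$ is a linear combination of its pullbacks under degeneracy maps of level prime to $p$.

Let $X$ be a finite Galois-stable set of such forms $f$. The image $\T_X$ of $\T$ in $\prod_X\overline\Q_p$ is spanned by the $T_n$ with $(n,Np)=1$. Suppose that a linear form $t\mapsto\sum c_ft(f)$ is integral on $\T_X$. The expansion of $F_f$ is $\sum_{(n,Np)=1}a_n(f)q^n/n$, so $\sum c_fF_f$ has integral expansion and is bounded by $1$ on $\mathcal U$. By duality, the desired values define an element of $\T_X\otimes\overline\Z_p$. It lies in $\T_X$, since the points $P_{D,D'}(f)$ are defined over $\Q_p$. We conclude by compactness of $\T$.
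\end{proof}

\begin{proposition}\label{prop:identity}
For every newform $f$ of weight $k$ and tame level dividing $N$,
$$\cL_{1,D'}(f)^2\,\sqrt D\,L(f\otimes\chi_D,k/2)=\cL_{D,D'}(f)^2\,L(f,k/2).$$
\end{proposition}

\begin{proof}
Let $k=2$. The forms $f$ and $f\otimes\chi_D$ have the same root number. If it is $-1$, both sides vanish. Otherwise the Gross--Zagier formula \cite[Thm.~I.6.3]{GZ} says that the $f$-component of $P_{D,D'}(f)$ has absolute height
$$C_f\,\sqrt{|D'|}\,L'(f\otimes\chi_{D'},1)\cdot\sqrt D\,L(f\otimes\chi_D,1),$$
where $C_f\ne0$ depends only on $f$. This also applies with $1$ in place of $D$. If the derivative vanishes, both points are torsion and we are done. If not, both points lie in the $\chi_{D'}$-part of $A_f(\Q(\sqrt{D'}))\otimes\Q$. Indeed, if $P_{D,D'}(f)$ is not torsion, then $L(f\otimes\chi_D,1)\ne0$, and its $\chi_D$-part vanishes by (F4). The $\chi_{D'}$-part is a line over the Hecke field, again by (F4). On this line $\log_{\omega_f}^2$ is proportional to the height of the $f$-component, and the identity follows.

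For general $k$, put $n_a=\left(\begin{smallmatrix}1&a/D\\0&1\end{smallmatrix}\right)$ and
$$\theta_D=\sum_{a\bmod D}\chi_D(a)\,n_a^{-1}\otimes n_a\bigl((\infty)-(0)\bigr)\in\cM_N.$$
Let $H\subset K$ be the diagonal subgroup. Let $\Xi$ be $\Sym_k$ tensored with a smooth representation, let $\lambda$ be an $H$-invariant linear form on $\Xi$, and let $\mu:\cM_N\to\Xi$ lie in the eigenspace of $f$. Birch's formula for twisted Mellin transforms gives
$$\lambda\mu(\theta_D)=C(\lambda,\mu)\,\sqrt D\,L(f\otimes\chi_D,k/2).$$
The constant does not depend on $D$, because $\chi_D$ is locally trivial at $Np\infty$. It is nonzero for the pair $(\lambda,\mu)$ given by the newvector.

Choose $e\in\fe$ with $e(f)\ne0$, and put $y=e(\cL_{1,D'}^2\theta_D-\cL_{D,D'}^2\theta_1)$. By the case $k=2$, and since $e$ kills Eisenstein symbols, every $HK_n$-invariant form kills $y$. Lemma \ref{lem:M} gives $\lambda\mu(y)=0$, which is the assertion.
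\end{proof}

Let $\fj\subset\T$ be the ideal generated by all $\cL_{1,D'}$, and $\fj'$ the ideal generated by all $\cL_{D,D'}$. We record four consequences of (F5), (F6), the Gross--Zagier formula and the proposition.
\begin{enumerate}
\item[(i)] If $k=2$, then $\fj'(f)\ne0$. Hence the zero set of $\fj'$ has density zero.
\item[(ii)] If $k=2$ and $\fj(f)\ne0$, then $f$ has analytic rank at most one.
\item[(iii)] If $L(f,k/2)\ne0$ and $\fj'(f)\ne0$, then $\fj(f)\ne0$.
\item[(iv)] If $f$ has root number $+1$ and $\fj(f)\ne0$, then $L(f,k/2)\ne0$.
\end{enumerate}
For (iv), choose $D'$ with $\cL_{1,D'}(f)\ne0$, and then $D$ with $L(f\otimes\chi_D,k/2)\ne0$.

\subsection{Induction on the level}

\begin{proposition}\label{prop:j}
For all $p$ and all $N$ prime to $p$, the zero set of $\fj$ has density zero.
\end{proposition}

\begin{proof}
Call this assertion $(a_{N,p})$. Let $(b_N)$ be the assertion that the newforms of level dividing $N$, with root number $+1$ and $L(f,k/2)=0$, form a negligible set.

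Then $(b_N)$ implies $(a_{N,p})$, by (i), (iii) and Lemma \ref{lem:signs}(1). Moreover $(a_{N,p})$ implies $(b_{Np^m})$ for all $m$. This follows from (iv) and the second part of Lemma \ref{lem:rank}, applied to $\cM_N/\fj\cM_N$ and the subgroup of level $\Gamma_0(p^m)$. Adding one prime at a time, we are reduced to $(a_{1,2})$.

So let $p=2$ and $N=1$. Let $K'\subset K$ be defined by $g_{21}\equiv0$ and $g_{11}\equiv g_{22}$ modulo $4$. It is a pro-$2$ subgroup of index $12$. It is torsion free, since involutions have trace zero. Hence $\Z_2[[K']]$ is a domain \cite{AB}. The group $K'\cap\PGL_2(\Z)=\Gamma_0(4)/\pm1$ is free of rank two and has index $12$ in $\PGL_2(\Z)$. Therefore
$$\cM_1=\Z_2[[K']][1/2]\otimes_{\Z[\Gamma_0(4)]}\St$$
has rank one over this domain. The weight two newform of level $32$ has nonzero central value, so by (i) and (iii) some $t\in\fj$ is nonzero on $\cM_1$. As $\cM_1$ is torsion free of rank one, $\cM_1/t\cM_1$ is torsion.
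\end{proof}

\begin{theorem}\label{thm:density}
Suppose that $t\in\T$ vanishes at all non-CM newforms of weight two, analytic rank one and tame level dividing $N$. Then $t$ vanishes at all newforms of tame level dividing $N$.
\end{theorem}

\begin{proof}
Otherwise $t\cM_N\ne0$, so the set where $t\ne0$ has positive density by Lemma \ref{lem:M}. By Lemma \ref{lem:signs}(2), its members of weight two and root number $-1$ contribute $\gg p^{3n}$ at level $K_n$. Forms with $\fj(f)=0$ contribute $o(p^{3n})$. There are $O(p^n)$ CM forms at this level, and each contributes $O(p^n)$. Any remaining form has analytic rank one by (ii), which is a contradiction.
\end{proof}

From now on all newforms have weight two. For a finite set $X$ of them, let $R_X$ be the image of $\Z_p[[G]]$ in $\prod_{h\in X}\End(V_h)$.

\begin{corollary}\label{cor:approx}
Let the factors of $W$ have tame level dividing $N$, and let $s\in\T$ vanish at none of them. For every $n$, the action on $W[p^n]$ factors through $R_X$ for a finite set $X$ of non-CM newforms $h$ of analytic rank one and tame level dividing $N$, with $s(h)\ne0$. In particular, $W[p^n]$ embeds in an object of $\cW$ with factors in $X$.
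\end{corollary}

\begin{proof}
If $a\in\Z_p[[G]]$ kills all such $V_h$, then $s\tr(ag)$ vanishes at the factors of $W$ for every $g\in G$, by the theorem. So $a$ kills $V$. The annihilator of $W[p^n]$ is open, so by compactness finitely many $h$ suffice. Finally, write $W[p^n]=R_X^r/T'$ and embed it in $R_X^r[1/p]/T'$.
\end{proof}

If $W$ lies in one block, we may and always do take $X$ in that block.

\section{Construction of visible classes}\label{sec:construction}

We fix a block and use the notation of \S\ref{subsec:cocycles}. Throughout, $W=V/T$ lies in this block and is unramified outside $S$.

\subsection{Classes ramified at one prime}

Say that $\sigma\in G$ is \emph{detecting} if it acts on $V$ as $\tau$, and evaluation at $\sigma$ gives an injection $H^1(G_S,V)\to V/(\tau-1)V$.

\begin{proposition}\label{prop:ramified}
Let $\sigma$ be detecting. There is an integer $b$ with the following property. Given $m$, let $\ell\notin S$ be a prime with $\varphi_\ell$ sufficiently close to $\sigma$ in $G_S$. Then every element of $p^b(\tau-1)W[p^m]$ is the value at $\iota_\ell$ of a visible class in $H^1(G_{S\cup\{\ell\}},W[p^m])$.
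\end{proposition}

\begin{proof}
Write $\varphi=\varphi_\ell$ and $\iota=\iota_\ell$. Note that $\ell\to-1$ in $\Z_p$ as $\varphi\to\sigma$.

\medskip\noindent\textbf{Step 1. Level raising.}
Choose a map $i:W\to J_0(N_0)[p^\infty]^\nu$ with finite kernel, with $N_0$ supported on $S$. If $\varphi$ is close to $\sigma$, then $\varphi=\ell$ on $(\tau-1)W[p^n]$. By Lemma \ref{lem:ihara}, the map $u_\ell i$ sends this group into the subvariety $B\subset J_0(N_0\ell)^\nu$ made of the factors with split toric reduction at $\ell$. The $G$-module generated by $(\tau-1)W[p^n]$ contains a fixed multiple of $W[p^n]$ by (F1). The kernel of $u_\ell i$ has exponent bounded independently of $\ell$. For $n$ large, $W[p^m]$ is therefore a subquotient of $B[p^\infty]$.

Choose $s_0$ in the ideal generated by the $\tr((\iota-1)g)$, vanishing at no factor of $B$. Apply Corollary \ref{cor:approx} to $B[p^\infty]$ with $s=(\tr(\varphi)+1+\ell)s_0$. A form whose level is not divisible by $\ell^2$, and at which $s\ne0$, has split toric reduction at $\ell$. Thus $W[p^m]$ is a module over $R=R_X$, where the forms in $X$ lie in our block, have analytic rank one, are unramified outside $S\cup\{\ell\}$, and have split toric reduction at $\ell$.

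\medskip\noindent\textbf{Step 2. An identity for cocycles.}
Let $\cF$ be the free profinite group on $g_1,\dots,g_d$, and let $w\in\cF$ lift $\sigma$. As $V$ is finite dimensional, the Fox derivatives of finitely many relations $r_j$ of $\Pi_S$ cut out the cocycles in $V^d$. Let $\Phi$ consist of these rows and of the row expressing $(w+1)z(w)$. Since $\sigma$ is detecting, the kernel of $\Phi$ on $V^d$ is $\partial V$. Choose $h_0,h_1$ as in Lemma \ref{lem:homotopy}(1). They do not depend on $\ell$.

In $\Pi_{S\cup\{\ell\}}$ we have $r_j=v_j$ and $\varphi=v_0w'$. Here $w'\in\cF$ is close to $w$, and the $v_j$ are words in the $g_i$ and $\iota$ that become trivial on setting $\iota=1$. Let $\Phi_\ell$ consist of the Fox derivatives with respect to the $g_i$ of the $r_jv_j^{-1}$, and of $\varphi-\ell$ times those of $v_0w'$. On $V^d$, we have $\Phi_\ell\to\Phi$ as $\varphi\to\sigma$.

Put $\Psi=\partial h_0+h_1\Phi_\ell$ and $t=t_\Psi$. For $\varphi$ close to $\sigma$, the operator $t^2$ acts on $W[p^m]$ as a unit times $p^b$, with $b$ independent of $m$ and $\ell$. Write $\vec z=(z(g_i))_i$. For a cocycle on $\Pi_{S\cup\{\ell\}}$ with $(\varphi-\ell)z(\varphi)=0$, the vector $\Phi_\ell\vec z$ is a fixed column times $z(\iota)$. Lemma \ref{lem:homotopy}(2) therefore gives a column $a$ over $\Z_p[[G]]$ such that, for cocycles with values in any $V_h$, $h\in X$,
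\begin{equation}\label{eq:cramer}
(\varphi-\ell)z(\varphi)=0\ \text{ and }\ h_0\vec z=0\quad\Longrightarrow\quad t\vec z=a\,z(\iota).
\end{equation}

\medskip\noindent\textbf{Step 3. An integral Kummer class.}
Let $h\in X$ with $t(h)\ne0$. By (F4), the cocycles representing Kummer classes in $V_h$ form an $E_h$-space of dimension three. They are coboundaries at $\ell$, so $z(\varphi)$ and $z(\iota)$ lie on the line $(\varphi-1)V_h=\ker(\varphi-\ell)$. Those with $h_0\vec z=0$ form a nonzero subspace. By \eqref{eq:cramer}, the map $z\mapsto z(\iota)$ is injective on this subspace, hence onto the line.

As a left module, $R[1/p]$ is a sum of $V_h$'s. So there is a Kummer cocycle $z$ with values in $R[1/p]$ which satisfies $h_0\vec z=0$ and $z(\iota)=\varphi-1$ on the components where $t\ne0$, and which is zero on the others. Then $t^2\vec z=ta(\varphi-1)$ and $t^2z(\iota)=t^2(\varphi-1)$. Hence $t^2z$ takes values in $R$. For $x\in W[p^m]$, push it forward along $R\to W[p^m]$, $r\mapsto rx$. The result is visible by Lemma \ref{lem:vis}, and its value at $\iota$ is $t^2(\tau-1)x$.
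\end{proof}

\subsection{A criterion for visibility}

The obstruction mentioned in the introduction is measured by the group
$$Z_S(W)=\{z\in H^1(G_S,W):\ z(\sigma)\in(\tau-1)W\text{ whenever $\sigma$ acts on $W$ as }\tau\}.$$

\begin{proposition}\label{prop:criterion}
Suppose that all factors of $W$ have analytic rank one. Let $c\in H^1(\Q,W)$ be locally divisible, and let $t\in\T$ kill $Z_S(W^*)$. Then $tc$ is visible.
\end{proposition}

\begin{proof}
Let $f$ be a factor. By (F3), (F4) and (F5), the space $H^1(G_S,V_f)$ injects into the plane $H^1(\Q_p,V_f)$. Its image is isotropic, so it is the line of Kummer classes. Hence the divisible part of $H^1(G_S,W)$ is visible. Let $p^{b_1}$ kill the finite quotient.

Let $G_W$ be the kernel of the action on $W$. By (F2), a nonzero Kummer class restricts to a homomorphism $G_W\to V_f$ whose image spans $V_f$. Its composite with $V_f\to V_f/(\tau-1)V_f$ is nonzero, so it has nowhere dense fibers. Thus the detecting elements are dense in $\tau G_W$. Since $H^1(G_S,W^*)$ is Artinian, finitely many detecting elements $\sigma_1,\dots,\sigma_r$ suffice to define $Z_S(W^*)$. Let $b$ work in Proposition \ref{prop:ramified} for all of them. Put $a=b+b_1+1$, and suppose $p^mc=0$. Choose a set $P$ of $r$ primes whose Frobenius elements are sufficiently close to the $\sigma_i$, in terms of $m+a$.

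We claim that $tc=p^ac'$ for some $c'\in H^1(G_{S\cup P},W)$. The image $\delta c$ of $c$ in $H^2(G_{S\cup P},T)$ is locally trivial, and we must show that $t\,\delta c$ vanishes modulo $p^a$. By Poitou--Tate duality \cite[I.4]{Mi}, it suffices to pair it with each locally trivial class $z\in H^1(G_{S\cup P},W^*[p^a])$. The pairing depends only on the image of $z$ in $H^1(G_S,W^*)$. Now $z$ lies in the finite group $H^1(G_S,W^*[p^a])$ and vanishes at $P$, so this image lies in $Z_S(W^*)$. It is killed by $t$, and the claim follows.

For $\ell\in P$, the value $c'(\iota_\ell)$ lies in $W[p^{m+a}]^{\tau=-1}$. So $p^{b+1}c'(\iota_\ell)$ lies in $p^b(\tau-1)W[p^{m+a}]$. By Proposition \ref{prop:ramified}, the class $p^{b+1}c'$ differs from an element of $H^1(G_S,W)$ by a visible class. Multiplying by $p^{b_1}$ completes the proof.
\end{proof}

\subsection{A uniform bound for the obstruction}

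When $p=2$ we need the following condition, which will be arranged by twisting.
\begin{enumerate}
\item[$(*)$] There are odd primes $\ell_1,\dots,\ell_j$, unramified in $L$, whose inertia groups act on each factor of $W$ through $\pm1$, and on no factor are all of these actions trivial.
\end{enumerate}

\begin{proposition}\label{prop:uniform}
Assume $(*)$ if $p=2$. There is $s\in\T$, vanishing at no factor of $W$, and for each $r$ there is an integer $a(r)$, with the following property. For every set $Q$ of at most $r$ primes, some $t\in\T$ acts on $W$ as $p^{a(r)}$ and kills $Z_{S\cup Q}(W')$ for all $W'$ in the block which are unramified outside $S\cup Q$ and have no factor where $s$ vanishes.
\end{proposition}

\begin{proof}
If $z\in Z_{S\cup Q}(W')$ and $g$ acts trivially on $W'$, then comparing $z(\tau g)$ with $z(\tau)$ gives
\begin{equation}\label{eq:minus}
z(g)\in(\tau-1)W'.
\end{equation}

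\noindent\textbf{Case 1: $p$ is odd.}
Take $s=1$. Start from the profinite group on $g_1=\tau,g_2,\dots,g_d$ and $r$ further letters, with the one relation $\tau^2=1$. Map it to $\Pi_S$ by killing the further letters. Let $\cF$ be its largest quotient in which the kernel $\cF^0$ of the map to $\mathrm{Gal}(L/\Q)$ is pro-$p$. Then $\cF$ surjects onto each $\Pi_{S\cup Q}$, compatibly with the action on $V$. Let $C$ be the centralizer of $\tau$ in $\cF^0$. As $p$ is odd, $\tau$-fixed elements lift along equivariant surjections of pro-$p$ groups.

For $x,y\in C$, the commutator $[x,y]$ acts trivially on $W'$, because $x$ and $y$ preserve both eigenlines of $\tau$ in each factor. For $z\in Z_{S\cup Q}(W')$, the value $z([x,y])$ is fixed by $\tau$. It is therefore zero by \eqref{eq:minus}.

We claim that a cocycle $z:\cF\to V$ vanishing on all these commutators is a coboundary. By (F2), some $x\in C$ acts on $V$ as a scalar different from $1$. Normalize $z$ so that $z(x)=0$. Then $0=z([x,y])=(x-1)z(y)$ for $y\in C$, so $z$ vanishes on $C$. The image under $z$ of the kernel of the action of $\cF^0$ on $V$ thus spans a subrepresentation with no nonzero $\tau$-fixed vector. This subrepresentation is zero, and (F2) gives the claim.

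Hence finitely many commutators and relations of $\cF$ give a matrix $\Phi$ of Fox derivatives whose kernel on $V^{d+r}$ is $\partial V$. Form $\Psi=\partial h_0+h_1\Phi$ by Lemma \ref{lem:homotopy}(1). It does not depend on $Q$. Map it to $\Z_p[[\Pi_{S\cup Q}]]$ and put $t=t_\Psi$. On $W'$, the matrix $\Psi$ preserves coboundaries, and sends cocycles representing $Z_{S\cup Q}(W')$ to coboundaries. So $t=P(\Psi)\Psi$ kills this group. It acts on $W$ as a nonzero integer depending only on $r$, and we rescale by a unit.

\medskip\noindent\textbf{Case 2: $p=2$.}
Write $\iota_i=\iota_{\ell_i}$ and $\varphi_i=\varphi_{\ell_i}$. Put $t_1=\sum_i(2-\tr(\iota_i))$ and
$$s=t_1\prod_i\Bigl(\bigl(\tr(\varphi_i)^2-(1+\ell_i)^2\bigr)\prod_\zeta\bigl(\tr(\iota_i)-\zeta-\zeta^{-1}\bigr)\Bigr),$$
where $\zeta\ne\pm1$ runs over the $(\ell_i^2-1)$-th roots of unity. By $(*)$ and the Weil bound, $s$ vanishes at no factor of $W$. Every form $h$ in the block is tame at $\ell_i$. If $s(h)\ne0$, then $\iota_i$ has eigenvalues $\pm1$ and no monodromy on $V_h$, so it is a scalar. Thus the $\iota_i$ are central in the image of $G$ on $W'$, and $t_1$ kills the cohomology of this image.

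By (F1), the two-sided ideal generated by $1+\tau$ contains a Hecke operator $t_2$ acting on $W$ as a power of $2$. The values \eqref{eq:minus} form a $G$-submodule killed by $1+\tau$, hence by $t_2$. So $t_2z$ is inflated from the image of $G$, and $t_1t_2z=0$. A suitable multiple of $t_1t_2$ is the required $t$.
\end{proof}

\section{Removal of the obstruction}\label{sec:obstruction}

\subsection{First-order deformations in modular Jacobians}\label{subsec:TW}

Suppose that $W$ has no CM factor and that $2,3\in S$. The Lie algebra of the image of $\ker\varepsilon$ is stable under conjugation by $\tau$, and it spans $\mathfrak{sl}_2(E_f)$ in each factor \cite{R1}. So it has a $\tau$-fixed element which is nonzero in every factor. Exponentiating a small multiple gives $\sigma\in\ker\varepsilon$ and $\alpha\in\T$ such that $\sigma$ acts as $\alpha^{\pm1}$ on $V^{\tau=\pm1}$, and each $\alpha(f)$ has infinite order. We may replace $(\sigma,\alpha)$ by a positive power.

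Call $q\notin S$ a \emph{Taylor--Wiles prime of level $n$} if $q\equiv1\pmod{p^{2n}}$ and $\varphi_q$ acts on $W[p^n]$ as $\sigma$. Fix $e\in\fe$ acting on $W$ as a power of $p$.

\begin{lemma}\label{lem:TW}
For each $r$ there is an integer $b$ with the following property. Let $Q$ be a set of $r$ Taylor--Wiles primes of level $n$, and put $M=W[p^n]$. Then there exist
\begin{itemize}
\item a power $J$ of a Jacobian $J_U$, with $U$ maximal outside $S\cup Q$,
\item a $G$-submodule $\cN\subset J[p^n]\times M^Q$ mapping onto $M^Q$, with kernel $\cN_0\subset J[p^n]$,
\item $G$-maps $j:M\to\cN_0$ and $j':\cN_0\to M$ with $j'j=p^b$,
\end{itemize}
such that
\begin{equation}\label{eq:inertia}
(\iota_q-1)y=j(\tau x_q)\qquad\text{for all }(y,x)\in\cN,\ q\in Q.
\end{equation}
\end{lemma}

\begin{proof}
Fix maps $i:W\to J_0(N_0)[p^\infty]^\nu$ and $i'$ in the other direction, with $i'i$ a power of $p$. Here $N_0$ is supported on $S$ and divisible by $36$. Let $U_0$ have level $\Gamma_0(N_0\prod q)$. Let $\Delta=\prod_q\Delta_q$, where $\Delta_q$ is the quotient of $\F_q^\times$ of order $p^n$. Let $U$ be the kernel of the map $U_0\to\Delta$ given by $g_{11}/g_{22}$, and put $J=J_U^\nu$.

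The map $\pi:X_U\to X_{U_0}$ is an \'etale $\Delta$-cover. The action of $G$ on $H^0$ and $H^2$ of these curves is abelian. The Hochschild--Serre spectral sequence therefore shows that $e$ kills the kernel and cokernel of $\pi^*:J_{U_0}^\nu[p^n]\to J[p^n]^\Delta$, and that $e^2$ kills $H^1(\Delta,J[p^n])$. In particular $e^2(\pi^*)^{-1}$ is a well-defined $G$-map on $J[p^n]^\Delta$. With $\mathrm{pr}:X_{U_0}\to X_0(N_0)$ the projection, put
$$j_1=e^2\pi^*\prod_q(U_q-\alpha^{-1})\,\mathrm{pr}^*\,i,\qquad j'=i'\,\mathrm{pr}_*\,e^2(\pi^*)^{-1}.$$
On $M$ we have $T_q=\alpha+\alpha^{-1}$ and $q=1$. The relation $U_q^2-T_qU_q+q=0$ on old forms gives $U_qj_1=j_1\alpha$. At a single prime, $\mathrm{pr}_*U_q\mathrm{pr}^*=qT_q$ and $\mathrm{pr}_*\mathrm{pr}^*=q+1$. Hence $j'j_1=i'i\,e^4(\alpha-\alpha^{-1})^r$.

The forms in $J_U$ are tame principal series or twists of Steinberg at $q$. By local-global compatibility \cite{Ca}, for a suitable Frobenius lift and a generator $\delta_q$ of $\Delta_q$ we have
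$$(\varphi_q-qU_q^{-1})(\iota_q-\delta_q)=0=(\iota_q-\delta_q^{-1})(\varphi_q-U_q)$$
on $V_pJ$. Also $(\iota_q^{p^n}-1)^2=0$ there. So $\iota_q^{p^{2n}}=1$ on $J[p^n]$, and $\varphi_q$ commutes with $\iota_q$ on $J[p^n]$. If $y\in J[p^n]$ and $(\delta_q-1)^2y=0$, subtracting the two relations gives
\begin{equation}\label{eq:lgc}
(U_q-U_q^{-1})(\iota_q-1)y=(2\varphi_q-U_q-U_q^{-1})(\delta_q-1)y.
\end{equation}

Let $\cN_1$ be the module of pairs $(y,x)\in J[p^n]\times M^Q$ with $(\delta_q-1)y=j_1x_q$ for all $q$. It maps onto $M^Q$, thanks to the factor $e^2$ in $j_1$. Let $U_q$ act on it by $(y,x)\mapsto(U_qy,\alpha x)$. On $\cN_1$, the right side of \eqref{eq:lgc} equals $j_1((\alpha-\alpha^{-1})\tau x_q)$. Hence \eqref{eq:inertia} holds, with $j_1$ for $j$, on $\cN_2=\prod_q(U_q-U_q^{-1})\cN_1$. This module maps onto $(\alpha-\alpha^{-1})^rM^Q$.

Choose a multiple $\beta\in\T$ of $(\alpha-\alpha^{-1})^r$ such that $i'i\,e^4(\alpha-\alpha^{-1})^r\beta$ acts on $W$ as a power $p^b$. It does not depend on $n$ or $Q$. Now take $j=j_1\beta$ and
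$$\cN=\{(y,x):(y,\beta x)\in\cN_2\}+(jM\times0).\qedhere$$
\end{proof}

\subsection{A local-global lemma}

\begin{lemma}\label{lem:two}
Let $\Pi$ be a profinite group, and let $Y_1\to M\leftarrow Y_2$ be surjections of finite $\Pi$-modules. For $i=1,2$, let $\iota_i\in\Pi$ act trivially on $Y_{3-i}$, and suppose that $Y_i^{\iota_i}\to M$ is zero. Let $g$ run over a set of generators of $\Pi$ containing $1$. If a class in $H^1(\Pi,Y_1\times_MY_2)$ vanishes on the procyclic groups generated by $\iota_1$, by $\iota_2$ and by each $\iota_1g\iota_2g^{-1}$, then its image in $H^1(\Pi,M)$ is zero.
\end{lemma}

\begin{proof}
View the class as a torsor $\mathcal E$ with $\Pi$-action, and let $\mathcal E_1,\mathcal E_2,\mathcal E_0$ be the induced torsors under $Y_1,Y_2,M$. Each listed element has a fixed point on $\mathcal E$. It follows that $\iota_i$, and hence each of its conjugates, acts trivially on $\mathcal E_{3-i}$. Moreover, all fixed points of $\iota_i$ on $\mathcal E_i$ have the same image $x_i\in\mathcal E_0$. A fixed point of $\iota_1g\iota_2g^{-1}$ on $\mathcal E$ maps to a fixed point of $\iota_1$ on $\mathcal E_1$, and to a fixed point of $g\iota_2g^{-1}$ on $\mathcal E_2$. Thus $x_1=gx_2$ for every $g$ in our set. So $x_1=x_2$ is fixed by $\Pi$.
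\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}\label{thm:main}
For every $W\in\cW$, every locally divisible class $c\in H^1(\Q,W)$ is visible.
\end{theorem}

\begin{proof}
\textbf{Step 1. Reductions and constants.}
We may assume that $W$ lies in one block. By Corollary \ref{cor:approx}, Remark \ref{rem:move} and Lemma \ref{lem:vis}(2), we may assume that it has no CM factor.

If $p=2$, we may also assume $(*)$. To see this, take a good representative $c_m$ and $n\ge m+b_W$. Choose $n$ primes $\ell_i\equiv1\pmod4$ outside $S$ at which $c_m$ vanishes, and let $H$ be the Galois group of $\Q(\sqrt{\ell_1},\dots,\sqrt{\ell_n})$. The diagonal embeds $W[2^n]$ in the kernel of the sum map $W\otimes\Z[H]\to W$. This kernel is an object of $\cW$ whose factors are the twists of those of $W$ by the nontrivial characters of $H$. We replace $W$ by it.

Now fix $S\ni2,3$, generators $g_1,\dots,g_d$ and a good representative $c_m$. Fix $\sigma$ as in \S\ref{subsec:TW}, acting trivially on the field cut out by $W[p^m]$ and $c_m$. The cohomology groups of $G_S$ with values in $\End(T)$ are finitely generated. So there is $\rho$ such that, for all $i$, every subgroup of $H^1(G_S,\End(T)/p^i)$ can be generated by $\rho$ elements. Put
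$$r=2\rho+2,\qquad r'=d+r+3.$$
Take $b$ from Lemma \ref{lem:TW}, and take $s$ and $a'=a(r+r')$ from Proposition \ref{prop:uniform}. Choose a left multiple $s'\in\T$ of $p^{2b}(2e)^{r'}s$ acting on $W$ as a power $p^{b'}$. Finally put
$$a=2a'+2b',\qquad n=m+a+b+2b'+b_W.$$

\medskip\noindent\textbf{Step 2. An integral deformation.}
Choose a set $Q=Q_1\sqcup Q_2$ of Taylor--Wiles primes of level $n$ at which $c_m$ vanishes, with $\#Q_i=\rho+1$. Apply Lemma \ref{lem:TW}, and let $\kappa:\cN\to E$ be the pushout along $j'$. Its kernel is $\ker j'$, and its image contains $p^bE$. After choosing a $\Z/p^n$-linear splitting, $E=M\times M^Q$ with action
$$g(x_0,x)=\Bigl(gx_0+\sum_q\xi_q(g)gx_q,\ gx\Bigr)$$
for cocycles $\xi_q$ with values in $\End(T)/p^n$. By \eqref{eq:inertia}, we have $\xi_q(\iota_q)=p^b\tau$, and $\xi_q(\iota_{q'})=0$ for $q'\ne q$.

Modulo $p^b$, the $\xi_q$ thus give classes in $H^1(G_S,\End(T)/p^b)$. By the choice of $\rho$, each $Q_i$ supports a relation $\sum_{q\in Q_i}\lambda_q\xi_q=0$ among these classes, with $\lambda_{q_i}=1$ for some $q_i\in Q_i$. Changing the splitting in the coordinates $q_i$, we may assume that
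$$\sum_{q\in Q_i}\lambda_q\xi_q=p^b\eta_i$$
for cocycles $\eta_i$ with values in $\End(T)/p^{n-b}$. Write $\iota_i=\iota_{q_i}$. Then $\eta_i(\iota_i)=\tau$ and $\eta_i(\iota_{3-i})=0$.

Let $Y=W[p^{n-b}]^3$, with action
$$g(y_0,y_1,y_2)=\bigl(gy_0+\eta_1(g)gy_1+\eta_2(g)gy_2,\ gy_1,\ gy_2\bigr).$$
We regard $W[p^{n-b}]$ as the submodule $y_1=y_2=0$. Define a $G$-map $\psi:Y\to p^bE$ by $x_0=p^by_0$ and $x_q=\lambda_qy_i$ for $q\in Q_i$. Its kernel is killed by $p^b$.

\medskip\noindent\textbf{Step 3. Division of the class.}
Put $\Sigma=S\cup Q$. Consider the elements $\iota_1$, $\iota_2$ and $\iota_1g\iota_2g^{-1}$, where $g$ is $1$, some $g_i$, or some $\iota_q$. For each of them choose a prime outside $\Sigma$ whose Frobenius has the same action on $J[p^n]$, on $M$, on $Y$, on $\mu_{p^n}$, and on the finitely many $G_\Sigma$-torsors under $Y[p^a]^*$. This gives a set $P$ of at most $r'$ primes, all congruent to $1$ modulo $p^n$.

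The module $Y[p^a]$ is the sum of its submodules $\{y_2=0\}$ and $\{y_1=0\}$, amalgamated over $W[p^a]$. Since $\tau$ is invertible, $\iota_i-1$ maps the $i$-th submodule onto $W[p^a]$, and it kills the other. So Lemma \ref{lem:two} applies to the Cartier duals. Every class in $H^1(G_\Sigma,Y[p^a]^*)$ that vanishes at $P$ therefore maps to zero in $H^1(G_\Sigma,W[p^a]^*)$.

Lift $c_m$ locally along $p^a:W[p^{m+a}]\to W[p^m]$, by zero on $\Sigma\setminus\{p\}$, and at $p$ by a class coming from $H^1(\Q_p,T)$. The obstruction to a global lift with these components is a class in the cohomology with compact support
$$H^2_c(G_\Sigma,W[p^a])\simeq H^1(G_\Sigma,W[p^a]^*)^\vee.$$
It is functorial in the coefficients. By Poitou--Tate duality \cite{Mi}, such a class vanishes once ramification at $P$ is allowed exactly when it kills the classes vanishing at $P$. We have just seen that this holds after passing from $W$ to $Y$. Hence there is
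$$c'\in H^1(G_{\Sigma\cup P},Y[p^{m+a}])\quad\text{with}\quad p^ac'=c_m$$
and with the prescribed components on $\Sigma$.

\medskip\noindent\textbf{Step 4. Removal of the ramification at $P$.}
Let $u:J[p^\infty]\to J'[p^\infty]$ be the composite of the maps $u_\ell$ for $\ell\in P$, and put $W_1=J'[p^\infty]/u(\ker j')$. Define $F_1:Y\to W_1$ by
$$F_1(v)=u(y),\qquad\text{where }(y,x)\in\cN\text{ satisfies }\kappa(y,x)=\psi(v).$$
The kernel of $\cN\to J[p^n]$ is killed by $p^b$, by \eqref{eq:inertia}. With Lemma \ref{lem:ihara}, this shows that $p^{2b}(2e)^{r'}$ kills $\ker F_1$.

We claim that $F_1(c')$ is locally divisible. Outside $P$ this follows from the construction of $c'$, Lemma \ref{lem:locp} and (F3). Let $\ell\in P$ correspond to $\gamma=\iota_1g\iota_2g^{-1}$. The element $v=c'(\iota_\ell)=(y_0,y_1,y_2)$ is fixed by $\gamma$, which means that $\tau y_1+g\tau g^{-1}y_2=0$. Take $(y,x)\in\cN$ above $\psi(v)$, so that $x_{q_i}=y_i$. By \eqref{eq:inertia},
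$$(\gamma-1)y=j(\tau y_1+g\tau g^{-1}y_2)=0.$$
The same argument, with one term omitted, applies to $\gamma=\iota_1$ and $\gamma=\iota_2$. So $y\in J[p^\infty]^{\varphi_\ell=\ell}$. By (F3), the image of $c'$ in $H^1(\Q_\ell,J[p^\infty]/\ker j')$ comes from $H^1(\Q_\ell,J[p^\infty])$. Lemma \ref{lem:ihara} shows that $u$ kills it, and the claim follows.

\medskip\noindent\textbf{Step 5. Conclusion.}
Let $W_2$ be the component of $sW_1$ in our block. The operator $s$ vanishes at none of its factors, and $sF_1$ maps $Y$ to $W_2$. By Corollary \ref{cor:approx}, we can embed $W_2[p^{n'}]$, for $n'$ as large as we like, in an object $W_3$ of the block, unramified outside $\Sigma\cup P$, whose factors have analytic rank one and satisfy $s\ne0$. Let $F:Y\to W_3$ be the composite of $sF_1$ with this embedding. By Remark \ref{rem:move}, the class $F(c')$ is locally divisible for large $n'$.

Proposition \ref{prop:uniform} gives $t\in\T$ which acts on $W$ as $p^{a'}$ and kills $Z_{\Sigma\cup P}(W_3^*)$. By Proposition \ref{prop:criterion}, the class $tF(c')$ is visible. Since $(t-p^{a'})^2=0$ on $Y$, so is
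$$p^{2a'}F(c')=(2p^{a'}-t)\,tF(c').$$
By Lemma \ref{lem:vis}(2), it is visible as a class with values in $F(Y)$.

The kernel of $F$ is killed by $s'$, and $(s'-p^{b'})^2=0$ on $Y$. So this kernel is killed by $p^{2b'}$, and $F(v)\mapsto p^{2b'}v$ is a well-defined surjection $F(Y)\to p^{2b'}Y$. Thus $p^{2b'}Y$ is modular, and the class $p^{2a'+2b'}c'=c_m$ is visible in $H^1(\Q,p^{2b'}Y)$. As $W[p^m]\subset p^{2b'}Y$, the class $c_m$ is visible.
\end{proof}

\begin{corollary}\label{cor:main}
Let $A$ be a modular abelian variety and let $n\ge1$. Then $\Sha(A/\Q)[n]$ is visible in a modular abelian variety containing $A$.
\end{corollary}

\begin{proof}
The finite group $\Sha(A/\Q)[n]$ is generated by elements of prime power order. A generator of $p$-power order lifts to a locally divisible class in $H^1(\Q,A[p^\infty])$. By Theorem \ref{thm:main} and Lemma \ref{lem:vis}(4), it dies in a modular abelian variety containing $A$. The sum of these varieties, amalgamated over $A$, is modular and kills every generator.
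\end{proof}

\begin{thebibliography}{BLLS}

\bibitem[AB]{AB} K. Ardakov and K. A. Brown, \emph{Primeness, semiprimeness and localisation in Iwasawa algebras}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem[AS]{AS} A. Agashe and W. Stein, \emph{Visibility of Shafarevich--Tate groups of abelian varieties}, J. Number Theory 97 (2002).

\bibitem[BD]{BD} M. Bertolini and H. Darmon, \emph{Iwasawa's main conjecture for elliptic curves over anticyclotomic $\Z_p$-extensions}, Ann. of Math. 162 (2005).

\bibitem[BDP]{BDP} M. Bertolini, H. Darmon and K. Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. 162 (2013).

\bibitem[BLLS]{BLLS} N. Bergeron, P. Linnell, W. L\"uck and R. Sauer, \emph{On the growth of Betti numbers in $p$-adic analytic towers}, Groups Geom. Dyn. 8 (2014).

\bibitem[Bo]{Bo} F. Bogomolov, \emph{Sur l'alg\'ebricit\'e des repr\'esentations $\ell$-adiques}, C. R. Acad. Sci. Paris 290 (1980).

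\bibitem[BSW]{BSW} A. Burungale, C. Skinner and X. Wan, \emph{A refined non-vanishing of the $p$-adic logarithm of a rational point on an abelian variety}, arXiv:2603.20886.

\bibitem[Ca]{Ca} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. \'Ecole Norm. Sup. 19 (1986).

\bibitem[CE]{CE} F. Calegari and M. Emerton, \emph{Bounds for multiplicities of unitary representations of cohomological type in spaces of cusp forms}, Ann. of Math. 170 (2009).

\bibitem[CM]{CM} J. Cremona and B. Mazur, \emph{Visualizing elements in the Shafarevich--Tate group}, Experiment. Math. 9 (2000).

\bibitem[Cr]{Cr} B. Creutz, \emph{Locally trivial torsors that are not Weil--Ch\^atelet divisible}, Bull. Lond. Math. Soc. 45 (2013).

\bibitem[DR]{DR} P. Deligne and M. Rapoport, \emph{Les sch\'emas de modules de courbes elliptiques}, Lecture Notes in Math. 349, Springer, 1973.

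\bibitem[EP]{EP} M. Emerton and V. Pa\v{s}k\=unas, \emph{On the density of supercuspidal points of fixed regular weight in local deformation rings and global Hecke algebras}, J. \'Ec. polytech. Math. 7 (2020).

\bibitem[FH]{FH} S. Friedberg and J. Hoffstein, \emph{Nonvanishing theorems for automorphic $L$-functions on $\mathrm{GL}(2)$}, Ann. of Math. 142 (1995).

\bibitem[FKP]{FKP} N. Fakhruddin, C. Khare and S. Patrikis, \emph{Relative deformation theory, relative Selmer groups, and lifting irreducible Galois representations}, Duke Math. J. 170 (2021).

\bibitem[FS]{FS} J. Fintzen and S. W. Shin, \emph{Congruences of algebraic automorphic forms and supercuspidal representations}, Camb. J. Math. 9 (2021).

\bibitem[GZ]{GZ} B. Gross and D. Zagier, \emph{Heegner points and derivatives of $L$-series}, Invent. Math. 84 (1986).

\bibitem[JS]{JS} D. Jetchev and W. Stein, \emph{Visibility of the Shafarevich--Tate group at higher level}, Doc. Math. 12 (2007), 673--696.

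\bibitem[KL]{KL} V. Kolyvagin and D. Logachev, \emph{Finiteness of the Shafarevich--Tate group and the group of rational points for some modular abelian varieties}, Algebra i Analiz 1 (1989); \emph{Finiteness of $\Sha$ over totally real fields}, Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991).

\bibitem[KW]{KW} C. Khare and J.-P. Wintenberger, \emph{Serre's modularity conjecture (I)}, Invent. Math. 178 (2009).

\bibitem[Ma]{Ma} S. Marshall, \emph{Bounds for the multiplicities of cohomological automorphic forms on $\mathrm{GL}_2$}, Ann. of Math. 175 (2012).

\bibitem[Mi]{Mi} J. S. Milne, \emph{Arithmetic duality theorems}, second edition, 2006.

\bibitem[R1]{R1} K. Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. 601, Springer, 1977.

\bibitem[R2]{R2} K. Ribet, \emph{Congruence relations between modular forms}, Proc. International Congress of Mathematicians (Warsaw, 1983).

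\bibitem[Ta]{Ta} M. Tamiozzo, \emph{Congruences of modular forms and modularity of Tate--Shafarevich classes}, arXiv:2402.07317.

\bibitem[TW]{TW} R. Taylor and A. Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. 141 (1995).

\bibitem[Xu]{Xu} H. Xue, \emph{Proportion of Hecke eigenforms with nonzero central $L$-values II}, arXiv:2612.44072.

\end{thebibliography}

\end{document}
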